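\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Lb{\underline{L}}\def\lb{\underline{\ell}}\def\bb{\underline{b}}
\def\Bfr{\mathfrak{B}}\def\Ffr{\mathfrak{F}}\def\Xfr{\mathfrak{X}}
\def\dk{\mathfrak{d}}\def\HH{\mathcal{H}}\def\EE{\mathcal{E}}
\def\TT{\mathcal{T}}\def\RR{\mathcal{R}}\def\KK{\mathcal{K}}
\def\ZZ{\mathcal{Z}}\def\DD{\mathscr{D}}\def\m{\mathbf{m}}
\def\Mor{\mathrm{Mor}}\def\les{\lesssim}\def\tr{\mathrm{tr}}
\def\nabc{{}^{(c)}\nabla}\def\DDc{{}^{(c)}\mathcal{D}}\def\hot{\widehat{\otimes}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\supp}{supp}

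\begin{document}
\title{Boundedness and Decay for the Teukolsky System\\ in Kerr--Newman Spacetime:\\ The Full Subextremal Range $a^2+Q^2<M^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove energy boundedness, integrated local energy decay and polynomial decay for the positive-spin Teukolsky system of coupled electromagnetic and gravitational perturbations of Kerr--Newman. The result holds for all $a^2+Q^2<M^2$ with $Q\neq0$, without symmetry assumptions. For rotating charged black holes such estimates were known when $|a|,|Q|\ll M$, and when $|a|\ll M$ in axial symmetry. We use the first order form of the system and a combined current whose divergence, on the polarizations carried by a null geodesic, does not see the coupling. This yields an energy--Morawetz estimate up to a compactly supported lower order term. That term is removed using Hintz's real-axis mode stability theorem.
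\end{abstract}

\section{Introduction}

The Kerr--Newman black holes solve the Einstein--Maxwell equations and have mass $M$, charge $Q$ and angular momentum $aM$. They are expected to be stable whenever $a^2+Q^2<M^2$. As in vacuum, a basic step is to control the gauge-invariant part of a linear perturbation. Giorgi \cite{G22} described its positive-spin half by four tensors $A,\Ffr,\Bfr,\Xfr$, which satisfy a coupled Teukolsky system. In \cite{G} she proved boundedness and decay for this system when $0<|a|,|Q|\ll M$. Here we remove both smallness assumptions.

\begin{theorem}[Main Theorem, rough version]
Let $a^2+Q^2<M^2$ and $Q\ne0$. Solutions $A,\Ffr,\Bfr,\Xfr$ of the Teukolsky system with regular data satisfy energy boundedness without loss of derivatives, integrated local energy decay, and an $r^p$ hierarchy. They decay pointwise up to and including the event horizon.
\end{theorem}

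The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor:decay}. They improve on \cite{G} in two further respects.
\begin{itemize}
\item The $r^p$ hierarchy has length six instead of two. In the normalization of \cite{G}, the range $0<p<2$ for the spacetime integrals of $A,\Ffr,\Bfr,\Xfr$ becomes $-2<p<4$.
\item With the $r$-weights of \cite{G}, the pointwise rate $\tau^{-1+\delta}$ becomes $\tau^{-5/2+2\delta}$ for $A,\Xfr$ and $\tau^{-2+2\delta}$ for $\Bfr,\Ffr$. For bounded $r$ it becomes $\tau^{-3+\delta}$.
\end{itemize}
Like \cite{G}, we treat neither the negative-spin system nor the metric perturbation. We do not estimate the $r$-weighted norms that \cite{G} attaches to its auxiliary Regge--Wheeler variables near infinity, since we do not need these variables. No uniformity is claimed as $Q\to0$ or $a^2+Q^2\to M^2$.

\subsection{Previous works}

\subsubsection{Reissner--Nordstr\"om and Kerr}

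For $a=0$, mode stability goes back to Moncrief and Chandrasekhar, see \cite{Ch}, and linear stability for $|Q|<M$ was proved in \cite{G20}. For $Q=0$ and $|a|<M$, the scalar wave equation was treated in \cite{DRSR}. The Teukolsky equation was treated by Shlapentokh-Rothman and Teixeira da Costa \cite{SRTdC} and by Millet \cite{Mi}; see \cite{Sz} for perturbations of Kerr.

\subsubsection{Kerr--Newman}

Civin \cite{Ci} treated scalar waves in the whole subextremal range. For coupled perturbations, He \cite{He} proved linear stability when $|a|,|Q|\ll M$. Giorgi and Wan \cite{GW} extended \cite{G} to $|a|\ll M$, $|Q|<M$ for axially symmetric solutions. The same range without symmetry was announced in \cite{G} as future work.

Hintz \cite{H} recently separated the coupled equations and proved mode stability on the real axis for all subextremal parameters. His theorem, recalled as Theorem \ref{thm:Hintz}, is an essential input here. Growing modes have since been excluded by Xu, Sang and Dai \cite{XSD} and by Guo, Wang and Liu \cite{GWL}. Our argument does not use these two papers, and we claim no novelty for the absence of growing modes. Mode stability by itself gives no bound on general solutions. To our knowledge, boundedness and decay for the coupled system were open beyond slow rotation.

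\subsection{Overview of the proof}

\subsubsection{The combined current}

The four transport equations in \cite{G} form a symmetric hyperbolic system, made of two Weyl equations coupled by terms of order zero. These terms are neither small nor antisymmetric. We show that, with the right relative weight, they cancel in the divergence of the sum of the two Weyl currents on every characteristic polarization. What remains is an exact derivative along null geodesics (Lemma \ref{lem:key}). This is a first order counterpart of the combined energy-momentum tensor of \cite{G}. The same relative weight appears in the chiral variables of \cite{H}. Physically, the identity reflects the lossless conversion between electromagnetic and gravitational waves at high frequency \cite{Ge}.

\subsubsection{The conditional estimate}

The identity allows us to use scalar multipliers for the system. We build one pseudodifferential energy which decreases up to a lower order term. Its ingredients are of known types: weighted estimates for Bianchi pairs near infinity \cite{CK,DR}, the redshift in its radial point form \cite{V}, a frequency dependent trapped radius \cite{TT}, the half-derivative estimate at trapping \cite{HV}, and an escape function integrated along the flow \cite{Doi}.

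\subsubsection{The lower order term}

The lower order term is removed by compactness and the Laplace transform, in the spirit of \cite{MST}. We then argue by continuity in the black hole parameters, as in \cite{DRSR}. For Kerr--Newman modes this route is suggested in \cite{H}.

\subsection{Outline of the paper}

Section \ref{sec:system} presents the system. Section \ref{sec:main} states the main theorem and derives it from three propositions. Section \ref{sec:prelim} studies the combined current and the null geodesics. The three propositions are proved in Sections \ref{sec:cond}, \ref{sec:modes} and \ref{sec:lot}. Appendix \ref{app} derives the scalar form of the equations.

\section{The Teukolsky system on Kerr--Newman spacetimes}\label{sec:system}

\subsection{The Kerr--Newman metric}

Let $\Delta=r^2-2Mr+a^2+Q^2$, with roots $r_-<M<r_+$, and set $q=r+ia\cos\theta$, $\alpha=ia\sin\theta$. In Boyer--Lindquist coordinates let
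\[
L=(r^2+a^2)\partial_t+\Delta\partial_r+a\partial_\phi,\qquad
\Lb=\frac{(r^2+a^2)\partial_t-\Delta\partial_r+a\partial_\phi}{\Delta},\qquad
\m=\partial_\theta+\frac{i}{\sin\theta}\partial_\phi+\alpha\partial_t .
\]
The metric is given by $|q|^2g^{-1}(\xi,\xi)=|\xi(\m)|^2-\xi(L)\xi(\Lb)$. Note that
\begin{equation}\label{eq:T}
L+\Delta\Lb-2\Re(\alpha\overline{\m})=2|q|^2\partial_t .
\end{equation}
Define $dt_+=dt+\frac{r^2+a^2}{\Delta}dr$, $d\varphi=d\phi+\frac a\Delta dr$ and, as in \cite{PM}, $\tau=t_+-2r-4M\log r$. In the coordinates $(\tau,r,\theta,\varphi)$,
\[
\Lb=\bb\,\partial_\tau-\partial_r,\qquad L=b\,\partial_\tau+\Delta\partial_r+2a\partial_\varphi,
\]
where
\[
\bb=2+\frac{4M}r,\qquad b=8M^2-2Q^2-\frac{4M(a^2+Q^2)}r .
\]
We work on $[0,\infty)_\tau\times\Sigma$, where $\Sigma=[M,\infty)_r\times\mathbb S^2$. There $\bb\ge2$ and $b\ge2M^2$, so $b\bb>a^2$. The level sets of $\tau$ are thus spacelike. They cross the event horizon and end at null infinity. Integrals and divergences refer to the measure $d\tau\,dr\,d\mathbb S^2$.

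\subsection{The Teukolsky system}

In \cite[Section 2.3]{G} the tensors $A,\Ffr,\Bfr,\Xfr$ satisfy two wave equations and four transport equations. We only use the transport equations. For a horizontal tensor $\Psi$ of rank $s$, let $\Psi^\circ=(|q|/q)^s\Psi(e_1,\dots,e_1)$ with $e_1=|q|^{-1}\partial_\theta$. In the outgoing frame of \cite{G}, set
\begin{equation}\label{eq:UV}
U=(U_1,U_2)=\Delta^2(A^\circ,\Xfr^\circ),\qquad
V=(V_1,V_2)=\Delta\Big(\frac{\bar q^3}{2Q}\Bfr^\circ,\,-2q\,\Ffr^\circ\Big),\qquad u=(U,V).
\end{equation}
The powers of $\Delta$ make $u$ regular at the horizon. The components $U_1,V_2$ have spin weight $2$, and $U_2,V_1$ have spin weight $1$. Let
\[
\eth=\m-\cot\theta,\qquad \eth'=\overline\m+2\cot\theta,\qquad
\mu_\pm=3\Big(M-\frac{Q^2}q\Big)\pm\frac{Q^2\bar q}{q^2}.
\]
By Appendix \ref{app}, the transport equations are equivalent to
\begin{equation}\label{eq:sys}
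\begin{aligned}
\Big(\Lb+\frac3{\bar q}\Big)U_1-\Big(\eth+\frac{3\alpha}{\bar q}\Big)V_1&=-\frac{\mu_-}QV_2,\\
\Big(L-\Delta'+\frac{3\Delta}{\bar q}\Big)V_1-\Big(\eth'-\frac{3\alpha}{\bar q}\Big)U_1&=\frac{\mu_+}QU_2,\\
\Big(\Lb+\frac3{\bar q}\Big)U_2-\Big(\eth'-\frac{3\alpha}{\bar q}\Big)V_2&=-\frac{4Qq}{\bar q^2}V_1,\\
\Big(L-\Delta'+\frac{3\Delta}{\bar q}\Big)V_2-\Big(\eth+\frac{3\alpha}{\bar q}\Big)U_2&=\frac{2Qq}{\bar q^2}U_1 .
\end{aligned}
\end{equation}
This is Chandrasekhar's system \cite[Ch.~11, (139)--(142)]{Ch}, called the positive spin system in \cite{H}. In the notation of \cite{H}, $U=\Delta^2(\psi_2,2Qk)$ and $V=\Delta(\psi_1,2Qs)$.

\subsection{The Cauchy problem}

Let $\zeta_1=\overline{U_1}V_1$, $\zeta_2=U_2\overline{V_2}$ and $\zeta=\zeta_1+\zeta_2$. The \emph{combined current} is
\[
J[u]=J_1[u]+J_2[u],\qquad J_i[u]=|U_i|^2\Lb+|V_i|^2L-2\Re(\zeta_i\m).
\]
It is the quadratic form of the principal part of \eqref{eq:sys}, and
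\[
J^\tau=\bb|U|^2+b|V|^2-2\Re(\alpha\zeta)\simeq|u|^2,\qquad J^r=\Delta|V|^2-|U|^2 .
\]
Hence \eqref{eq:sys} is symmetric hyperbolic. We write it as $\partial_\tau u+\HH u=0$.

Let $\DD$ be the space of data $v$ on $\Sigma$ such that $rv$ is smooth in $1/r\in[0,1/M]$ and on the sphere. It contains all smooth data of compact support. Since $-\Delta/r-\Delta'+3\Delta/\bar q=O(1)$, the system for $ru$ has smooth coefficients on the compactified slice. No flux enters at $r=M$ or at $r=\infty$. Therefore $\HH\DD\subset\DD$, and data in $\DD$ launch a unique solution with values in $\DD$, depending continuously on $(a,Q)$. Also $J^r\ge-c_*J^\tau$ for a constant $c_*$. So the solution in $\{r\le r'-c_*\tau\}$ depends only on the data in $\{r\le r'\}$.

\section{Energy quantities and statement of the Main Theorem}\label{sec:main}

\subsection{Definition of weighted energies}

We join the given black hole to a Reissner--Nordstr\"om one by decreasing $|a|$ to $0$, keeping $M$, $a^2+Q^2$ and the sign of $Q$ fixed. This compact family is indexed by $a$ and denoted $\mathcal I$. Along it $\Delta$ is fixed and $Q\neq0$. Fix $r_+<R_1<R_2$ such that all trapped null geodesics of the family lie in $R_1<r<R_2$, see Lemma \ref{lem:flow}.

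Let $\dk=(\partial_\tau,r\partial_r,\Omega_1,\Omega_2,\Omega_3)$, where the $\Omega_i$ generate the rotations of spin-weighted functions. For data $v$, the derivatives $\dk^\gamma v$ are those of the solution launched by $v$, so $\partial_\tau v=-\HH v$. With $|v|_\bullet^2=|U|^2+r^2|V|^2$, define
\begin{align*}
E^k_p[v]&=\sum_{|\gamma|\le k}\int_\Sigma r^{p-6}|\dk^\gamma v|^2,\qquad\qquad
B^k_p[v]=\sum_{|\gamma|\le k}\int_\Sigma r^{p-7}|\dk^\gamma v|_\bullet^2,\\
\Mor^k_p[v]&=\sum_{|\gamma|\le k}\int_{\Sigma\cap\{r\notin[R_1,R_2]\}}r^{p-7}|\dk^\gamma v|_\bullet^2+\|v\|^2_{H^{k-1/2}(\{r\le2R_2\})}.
\end{align*}
None of these degenerates at the horizon. The Morawetz norm loses half a derivative in the trapping region only. Our $p$ corresponds to $p+2$ in \cite{G}.

\subsection{Precise statement of the Main Theorem}

\begin{theorem}\label{thm:main}
Let $a^2+Q^2<M^2$ and $Q\neq0$. Let $0<p<6$ and let $k\ge2$ be an integer. There is $C=C(M,a,Q,p,k)$ such that every solution of \eqref{eq:sys} with data in $\DD$ satisfies
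\begin{equation}\label{eq:main}
\sup_{\tau\ge0}E^k_p[u(\tau)]+\int_0^\infty\Mor^k_p[u(\tau)]\,d\tau\le C\,E^k_p[u(0)] .
\end{equation}
\end{theorem}

The estimate extends by density to the completion of $\DD$. It also holds with $\Sigma$ replaced by $\Sigma\cap\{r\ge r_+\}$ on both sides. Indeed, exterior data extend boundedly in $H^k$ to $r\ge M$, and the extension does not affect the exterior solution.

\begin{corollary}\label{cor:decay}
For $0<p\le p'<6$ and $k\ge2$,
\begin{align*}
E^k_p[u(\tau)]&\les(1+\tau)^{p-p'}E^{k+6}_{p'}[u(0)],\\
r^{p-5}|U|^2+r^{p-4}|V|^2&\les(1+\tau)^{p-p'}E^{10}_{p'}[u(0)].
\end{align*}
In particular, for data in $\DD$, small $\delta>0$ and $\tau\ge1$, we have $|u|\les\tau^{-3+\delta}$ for bounded $r$, and for $r\ge R_1$
\[
r^{2+\delta}\big(|A|+|\Xfr|\big)\les\tau^{-5/2+2\delta},\qquad
r^{4+\delta}|\Bfr|+r^{2+\delta}|\Ffr|\les\tau^{-2+2\delta}.
\]
\end{corollary}

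\subsection{Logic of the proof}

Fix $k$ and $p$ as in Theorem \ref{thm:main}.

\subsubsection{The conditional energy--Morawetz estimate}

\begin{proposition}\label{prop:cond}
There are a compact set $\KK=\{r\le R_3\}\subset\Sigma$ and constants $c,C>0$ with the following property. For each $a\in\mathcal I$ there is a Hermitian form $\EE$ on $\DD$ such that $cE^k_p[v]\le\EE[v]:=\EE(v,v)\le CE^k_p[v]$ and
\begin{equation}\label{eq:cond}
c\,\Mor^k_p[v]\le2\Re\EE(\HH v,v)+2\|\iota v\|^2,\qquad \iota v:=C\,v|_\KK\in L^2(\KK).
\end{equation}
\end{proposition}

This is proved in Section \ref{sec:cond}. For solutions, \eqref{eq:cond} reads $\frac d{d\tau}\EE[u]+c\,\Mor^k_p[u]\le2\|\iota u\|^2$.

Let $\mathcal X\subset H^k_{\rm loc}(\Sigma)$ be the completion of $\DD$ for $\EE$. By Gr\"onwall's inequality, the evolution extends to a strongly continuous semigroup on $\mathcal X$. We denote its growth bound by $\sigma(a)$. The space $\DD$ is dense and invariant, so it is a core for the generator $-\HH$ \cite[Prop.~II.1.7]{EN}. By lower semicontinuity of $\Mor^k_p$, \eqref{eq:cond} then holds on the domain of $\HH$.

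\subsubsection{Mode solutions}

An \emph{admissible mode} of frequency $\omega$ is a distributional solution $v\ne0$ of $\HH v=i\omega v$ on $\Sigma$ with $\Mor^k_p[v]<\infty$.

\begin{proposition}\label{prop:modes}
Let $a\in\mathcal I$.
\begin{enumerate}
\item[(a)] There is no admissible mode with $\omega\in\mathbb R$.
\item[(b)] If $a=0$, or if \eqref{eq:main} holds for $a$, there is no admissible mode with $\Im\omega>0$.
\end{enumerate}
\end{proposition}

This is proved in Section \ref{sec:modes}.

\subsubsection{The lower order term and the proof of Theorem \ref{thm:main}}

Let $\iota^*:L^2(\KK)\to\mathcal X$ be the adjoint of $\iota$. For given $(a,\omega)$ and $C_*$, consider the following statement about $v$ in the domain of $\HH$ and $h\in L^2(\KK)$:
\begin{equation}\label{eq:res}
(\HH-i\omega)v=\iota^*h\quad\Longrightarrow\quad\|\iota v\|\le C_*\|h\| .
\end{equation}

\begin{proposition}\label{prop:lot}
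\begin{enumerate}
\item[(a)] Suppose that $\Im\omega_n\ge0$ and that \eqref{eq:res} fails at $(a_n,\omega_n)$ with $C_*=n$. Then a subsequence converges to a pair $(a,\omega)$ which has an admissible mode.
\item[(b)] Let $0<\sigma_0\le\infty$. Suppose that $\sigma(a)<\sigma_0$ and that \eqref{eq:res} holds for $0<\Im\omega<\sigma_0$. Then \eqref{eq:main} holds for $a$, with a constant depending only on $C_*$ and on the constants of Proposition \ref{prop:cond}.
\end{enumerate}
\end{proposition}

This is proved in Section \ref{sec:lot}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal A$ be the set of $a\in\mathcal I$ for which \eqref{eq:main} holds with some constant.

Suppose $a=0$ or $a\in\mathcal A$. By Proposition \ref{prop:modes}, $a$ has no admissible mode with $\Im\omega\ge0$. By Proposition \ref{prop:lot}(a), \eqref{eq:res} holds with one constant for all $\Im\omega\ge0$ and all parameters near $a$. By Proposition \ref{prop:lot}(b) with $\sigma_0=\infty$, these parameters lie in $\mathcal A$. Thus $\mathcal A$ is open and contains $0$.

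By Propositions \ref{prop:modes}(a) and \ref{prop:lot}(a), there are $\sigma_0>0$ and $C_*$ such that \eqref{eq:res} holds for all $a\in\mathcal I$ and $0\le\Im\omega<\sigma_0$. On $\mathcal A$ we have $\sigma(a)\le0$. So Proposition \ref{prop:lot}(b) gives \eqref{eq:main} with the same constant for all $a\in\mathcal A$. For fixed data in $\DD$ and a finite time interval, both sides of \eqref{eq:main} are continuous in $a$. Hence $\mathcal A$ is closed, and $\mathcal A=\mathcal I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:decay}]
Let $0<p\le p_1<6$ with $p_1-p\le1$, and let $\tau\ge1$. We have $\Mor^{k+1}_{p_1}\gtrsim B^k_{p_1}\gtrsim E^k_{p_1-1}$. By \eqref{eq:main} there is thus $\tau'\in[\tau,2\tau]$ with
\[
\tau E^k_{p_1-1}[u(\tau')]+E^k_{p_1}[u(\tau')]\les E^{k+1}_{p_1}[u(\tau)] .
\]
H\"older's inequality and \eqref{eq:main} give $E^k_p[u(2\tau)]\les\tau^{p-p_1}E^{k+1}_{p_1}[u(\tau)]$. Six such steps prove the first estimate. Sobolev's inequality on dyadic shells gives $r^{p-5}|U|^2\les E^2_p[u(\tau)]$ and
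\[
r^{p-4}|V|^2\les B^2_p[u(\tau)]\les\int_\tau^{\tau+1}B^3_p[u]\les E^4_p[u(\tau)].
\]
This proves the second estimate. For the stated rates take $p'=6-\delta$ and $p=\delta$, $1+2\delta$, $2+2\delta$, and use \eqref{eq:UV}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{The divergence of the combined current}

\begin{lemma}\label{lem:div}
Solutions of \eqref{eq:sys} satisfy $\Div J[u]=-\ZZ[u]$, where
\[
\ZZ[u]=\frac{6r}{|q|^2}\Big(|U|^2+\Delta|V|^2-2\Re(\alpha\zeta)\Big)-3\Delta'|V|^2+2\Re\Big(\mu\big(\overline{U_1}V_2-\overline{V_1}U_2\big)\Big)
\]
and $\mu=\frac3Q\big(M-\frac{Q^2}q-\frac{Q^2\bar q}{q^2}\big)$.
\end{lemma}

\begin{proof}
Multiply the four equations by $2\overline{U_1},2\overline{V_1},2\overline{U_2},2\overline{V_2}$ and take real parts. We have $\Div\Lb=0$, $\Div L=\Delta'$ and $\Div\m=\cot\theta$, and $\alpha(\zeta_i-\overline{\zeta_i})=2\Re(\alpha\zeta_i)$ is real. So the left sides of the equations for $(U_i,V_i)$ give
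\begin{equation}\label{eq:pair}
\Div J_i+\frac{6r}{|q|^2}\Big(|U_i|^2+\Delta|V_i|^2-2\Re(\alpha\zeta_i)\Big)-3\Delta'|V_i|^2 .
\end{equation}
The four right sides add up to
\[
-2\Re\Big[\Big(\frac{\mu_-}Q-\frac{2Q\bar q}{q^2}\Big)\overline{U_1}V_2-\Big(\frac{\mu_+}Q-\frac{4Q\bar q}{q^2}\Big)\overline{V_1}U_2\Big].
\]
Both coefficients in parentheses equal $\mu$.
\end{proof}

\subsection{The current along null geodesics}

For a real covector $\xi=-\omega\,d\tau+\eta$, with $\eta\in T^*\Sigma$, let
\[
\ell=-\xi(L),\qquad\lb=-\xi(\Lb),\qquad z=-\xi(\m),\qquad m=\xi(\partial_\varphi),\qquad K=(r^2+a^2)\omega-am .
\]
The future null cone is $\{\ell\lb=|z|^2,\ \ell,\lb\ge0,\ \xi\neq0\}$. We identify it with $T^*\Sigma\setminus0$ through $\xi\mapsto\eta$. By the definitions and \eqref{eq:T},
\begin{equation}\label{eq:K}
2K=\ell+\Delta\lb=2|q|^2\omega+2\Re(\alpha\bar z).
\end{equation}
A dot denotes the derivative along the Hamilton flow of $|z|^2-\ell\lb$. This flow conserves $\omega$, $m$ and $|z|^2$. In the coordinates $(t_+,r,\theta,\varphi)$ we have $\lb=\xi_r$ and $\ell=2K-\Delta\xi_r$. Hamilton's equations therefore give
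\begin{equation}\label{eq:Ham}
\dot r=\Delta\lb-\ell,\qquad\dot\lb=\beta\lb,\qquad\dot\ell=-\beta\ell,\qquad\text{where }\beta=4r\omega-\Delta'\lb .
\end{equation}
Moreover $\dot\tau=\bb\ell+b\lb-2\Re(\alpha\bar z)\simeq\ell+\lb$. Let $\Phi_s$ be the flow parametrized by $\tau$, and define
\[
\mathsf z=3\beta/\dot\tau,\qquad \TT f=\dot f/\dot\tau-\mathsf zf .
\]
A \emph{polarization} at $\xi$ is a vector in the kernel of the principal symbol of \eqref{eq:sys}.

\begin{lemma}\label{lem:key}
Every polarization $v$ at a future null covector satisfies $\ZZ[v]=\mathsf z\,J^\tau[v]$. Moreover $\TT(\lb^3)=0$, and $\TT(\ell^{-3})=0$ where $\ell\neq0$.
\end{lemma}

\begin{proof}
The kernel is two-dimensional and is given by
\[
\lb U_1=zV_1,\qquad\ell V_1=\bar zU_1,\qquad\lb U_2=\bar zV_2,\qquad\ell V_2=zU_2 .
\]
Since $\ell$ and $\lb$ do not both vanish, these relations imply
\[
\overline{U_1}V_2-\overline{V_1}U_2=0,\qquad\big(|U|^2,|V|^2,\zeta\big)=\nu\,(\ell,\lb,\bar z)
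\]
for some $\nu\ge0$. Thus $J^\tau[v]=\nu\dot\tau$, and \eqref{eq:K} gives $\ZZ[v]=\nu(12r\omega-3\Delta'\lb)=3\beta\nu$. The last claim follows from \eqref{eq:Ham}.
\end{proof}

\subsection{The null geodesic flow}

Here and in Section \ref{sec:cond} we treat $a\in\mathcal I$ as one more coordinate, constant along the flow. This makes all choices uniform in $a$. Compactness and convergence in the null cone are understood modulo dilations. Set
\[
\RR=\{r=r_+,\ \ell=0\},\qquad\Gamma=\{\dot r=0,\ \beta=0\},\qquad\rho=(r-r_+)^2+\ell/\lb,
\]
and $y=\dot r/\sqrt\Delta$ for $r>r_+$. The function $\Theta(r)=4r\Delta/\Delta'-r^2-a^2$ satisfies
\[
\Theta'=2r-\frac{2M\Delta}{(r-M)^2}>2(r-M),
\]
and it maps $(M,\infty)$ onto $\mathbb R$. For $\omega>0$ we may therefore define $x=r-\Theta^{-1}(-am/\omega)$.

\begin{lemma}\label{lem:flow}
For $\epsilon>0$ small and $R$ large the following hold.
\begin{enumerate}
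\item[(a)] On $\{\rho\le\epsilon\}$ we have $\beta<0$ and $\dot\rho\gtrsim\lb\rho$.
\item[(b)] On $\{r\ge R\}$ we have $\omega>0$, $K=r^2\omega(1+O(r^{-1}))$ and $\dot y>0$.
\item[(c)] On $\{\omega>0,\,r>r_+\}$ we have $\dot x=\sqrt\Delta\,y$, and $\dot y$ is a smooth positive multiple of $x$. The trapped set $\Gamma$ is compact and equals the subset $\{x=y=0\}$ of this region.
\item[(d)] As $\tau\to-\infty$, every trajectory tends to $\RR$, to $r=\infty$, or to $\Gamma$. The first two alternatives are open conditions. The set $\Gamma_+$ where the third holds is closed. On $\Gamma_+$ we have $\omega,\ell,\lb>0$, and $x\dot r>0$ off $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:K}, $\omega=O(\sqrt\rho)\lb$, so $\beta=(-\Delta'(r_+)+O(\sqrt\rho))\lb$. Now use
\[
\dot\rho=2(r-r_+)(\Delta\lb-\ell)-2\beta\ell/\lb .
\]

(b), (c) For $r>r_+$ we have $K>0$ and $|z|\le K/\sqrt\Delta$. Equations \eqref{eq:Ham} give
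\begin{equation}\label{eq:y}
\dot y=2K\Delta^{-3/2}\,\mathcal W,\qquad\mathcal W=4r\omega\Delta-\Delta'K=\Delta'\big(\omega\Theta(r)+am\big).
\end{equation}
Together with \eqref{eq:K}, this proves (b). If $\omega\le0$ then $\mathcal W<0$. If $\omega>0$ then $\mathcal W$ is a positive multiple of $x$. Where $\dot r=0$ we have $\mathcal W=\Delta\beta$. In $r\le r_+$ we have $\dot r<0$ except on $\RR$, where $\beta<0$. This identifies $\Gamma$. It is closed by definition and lies in $r_+<r<R$, so it is compact.

(d) Since $dr/d\tau$ is bounded below and $\dot r<0$ for $r<r_+$, trajectories exist for all negative times. Off $\Gamma$, a zero of $\dot r$ in $r>r_+$ is a strict minimum of $r$ if $\omega>0$ and $x>0$, and a strict maximum otherwise. So a trajectory off $\Gamma$ has at most one such zero, and $r$ has a limit as $\tau\to-\infty$. If the limit is finite, the limit set of the trajectory is invariant and $r$ is constant on it. It is therefore contained in $\RR$ or in $\Gamma$.

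By (a) and (b), the open sets $\{\rho<\epsilon\}$ and $\{r>R,\,\dot r<0\}$ are backward invariant. Their points tend to $\RR$ and to infinity respectively, locally uniformly. This proves openness. The conserved quantities $\omega$ and $\ell\lb$ are positive near $\Gamma$, hence on $\Gamma_+$. On $\Gamma_+\setminus\Gamma$ the function $xy/\omega$ tends to $0$ in the past, and by (c) it increases strictly while $r>r_+$. If the trajectory reaches $r_+$, then $x$ and $\dot r$ are negative from then on.
\end{proof}

\section{The conditional energy--Morawetz estimate}\label{sec:cond}

In this section we prove Proposition \ref{prop:cond}.

\subsection{Estimates near infinity and inside the black hole}

\begin{lemma}\label{lem:ends}
There are an interval $I=[r_0,R+1]$, with $M<r_0<r_+$ and $R>R_2$, a quadratic form $\EE_{\rm end}$ and a smooth function $\mathsf w(r)$ such that solutions satisfy
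\begin{equation}\label{eq:ends}
\frac d{d\tau}\EE_{\rm end}[u]+\sum_{|\gamma|\le k}\int_\Sigma\mathsf w\,|\dk^\gamma u|^2_\bullet\le0 .
\end{equation}
The density of $\EE_{\rm end}$ is nonnegative, is bounded by a multiple of that of $E^k_p$, and is comparable to it outside the interior of $I$. The function $\mathsf w$ vanishes near $[R_1,R_2]$ and is a positive multiple of $r^{p-7}$ outside the interior of $I$.
\end{lemma}

\begin{proof}
By \eqref{eq:pair}, for large $r$,
\[
-\Div(r^{p-6}J_i)=r^{p-7}\Big(p|U_i|^2+(6-p)r^2|V_i|^2+\mathrm{err}_i\Big).
\]
With $n_i^2=|U_i|^2+r^2|V_i|^2$, the errors obey
\[
|\mathrm{err}_1|\les r^{-1}n_1^2+n_1n_2,\qquad|\mathrm{err}_2|\les r^{-1}(n_2^2+n_1n_2).
\]
Fix $\Lambda$ large and let $\widetilde J=r^{p-6}(J_1+\Lambda J_2)$. Since $0<p<6$, we get $-\Div\widetilde J\gtrsim r^{p-7}|u|^2_\bullet$ for large $r$. Sources $f_U,f_V$ in the equations for $U,V$ add an error $O\big(r^{p-7}|u|_\bullet(r|f_U|+|f_V|)\big)$.

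Let $u_\gamma=\partial_\tau^n(r\partial_r)^j\Omega_{i_1}\cdots\Omega_{i_l}u$. Write $\gamma'\prec\gamma$ if $\gamma'$ has lower order, or the same order and more factors $\partial_\tau$. The $\Omega_i$ commute with the parts of $\eth,\eth'$ not involving $\partial_\tau$, and
\[
[r\partial_r,\Lb]=r^{-1}(r\partial_r)+O(r^{-1})\partial_\tau,\qquad[r\partial_r,L]=(r+O(1))(r\partial_r)+O(r^{-1})\partial_\tau .
\]
So $u_\gamma$ solves \eqref{eq:sys} with the extra terms $jr^{-1}U_\gamma$ and $jrV_\gamma$ on the left, and with sources satisfying
\[
r|f_U|+|f_V|\les\sum_{\gamma'\prec\gamma}|u_{\gamma'}|_\bullet+r^{-1}\sum_{|\gamma'|=|\gamma|}|u_{\gamma'}|_\bullet .
\]
The extra terms have a favorable sign. Choose constants $c_\gamma>0$ decreasing rapidly along $\prec$, and then $R$ large. For $r\ge R$ we obtain
\[
-\Div\sum_{|\gamma|\le k}c_\gamma\widetilde J[u_\gamma]\gtrsim r^{p-7}\sum_{|\gamma|\le k}|u_\gamma|^2_\bullet .
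\]

Next fix $M<r_0<r_1<r_+$. For $r\le r_1$ we have $-J^r\gtrsim|u|^2$. Hence, for $\Lambda'$ large, $-\Div\sum_\gamma e^{\Lambda'r}J[u_\gamma]\gtrsim\sum_\gamma|u_\gamma|^2$ there.

Cut off the first current in $[R,R+1]$ and the second in $[r_0,r_1]$. Let $\EE_{\rm end}$ be the flux of their sum through $\Sigma$. The boundary term at $r=M$ has a favorable sign. The one at infinity vanishes, because $u_\gamma=O(r^{-1})$ and $p<6$. The derivatives of the cutoffs are accounted for by taking $\mathsf w$ sufficiently negative where they are supported.
\end{proof}

Let $|\eta|^2=r^2\eta_r^2+|\eta_{\mathbb S^2}|^2$. The second term of \eqref{eq:ends} is a quadratic form of order $2k$ in $u(\tau)$. Its principal symbol is at least $\mathsf w_0(r)|\eta|^{2k}J^\tau$, for a continuous function $\mathsf w_0$ with the two properties listed for $\mathsf w$.

\subsection{Choice of the multiplier}

On $\{\omega>0\}$ let $f_0=\omega^{2k-3}\lb^3$. Then $\TT f_0=0$ by Lemma \ref{lem:key}.

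\begin{lemma}\label{lem:mult}
For every $N>0$ there is a smooth $f\ge0$ on the future null cone, homogeneous of degree $2k$ and supported over a compact subset of $\{r>M\}$, such that:
\begin{enumerate}
\item[(i)] $f>0$ for $r\in I$;
\item[(ii)] $\TT f<\mathsf w_0|\eta|^{2k}$ off $\Gamma$;
\item[(iii)] near $\Gamma$, $f=C_1f_0(1-Nxy/\omega)$ for a constant $C_1>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: trajectories leaving the trapped set.} Let $\vartheta$ be smooth, odd and nondecreasing, with $\vartheta(t)=t$ near $0$ and $\vartheta(t)=1$ for $t\ge2$. Set $\psi=x\,\vartheta(y/\omega)$ for $r>r_+$ and $\psi=-x$ for $r\le r_+$. Since $\dot r<0$ on $\Gamma_+\cap\{r=r_+\}$, the function $\psi$ is smooth near $\Gamma_+$. By Lemma \ref{lem:flow}(c),(d), $\dot\psi>0$ near $\Gamma_+$ except on $\Gamma$.

Let $\Upsilon>0$ satisfy $\Upsilon'<0$, with $\Upsilon(t)=1-t$ near $0$. Let $\chi_I\in C_c^\infty((M,\infty))$ equal $1$ near $I$ and be monotone on each side of $I$. Let $\chi\ge0$ be a cutoff of degree $0$ that equals $1$ near $\Gamma_+$ and is supported close to it. Define
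\[
f_\Gamma=\chi\,\chi_I\,f_0\,\Upsilon(N\psi).
\]
On $\Gamma_+$ we have $\dot\chi_I\le0$, so $\TT f_\Gamma\le0$ there. This inequality is strict on $(\Gamma_+\setminus\Gamma)\cap\{r\in I\}$, and also on a punctured neighborhood of $\Gamma$. The negative part of $\mathsf w_0$ is supported in $I$, away from $[R_1,R_2]$. Hence, for $C_1$ large, $C_1f_\Gamma$ satisfies (i) and (ii) outside a compact set disjoint from $\Gamma_+$.

We can thus choose a smooth $e\ge0$ of degree $2k$, with compact support in $\{r>M\}$ disjoint from $\Gamma_+$, such that
\begin{equation}\label{eq:e}
C_1\TT f_\Gamma-e<\mathsf w_0|\eta|^{2k}\ \text{ off }\Gamma,\qquad f_\Gamma+e>0\ \text{ for }r\in I .
\end{equation}

\emph{Step 2: the other trajectories.} Let
\[
e_s=\exp\Big(-\int_0^s\mathsf z\circ\Phi_{s'}\,ds'\Big)\,e\circ\Phi_s,\qquad f_T=\int_0^Te_s\,ds,
\]
where $e_s=0$ outside $\Phi_{-s}(\supp e)$. Then $\TT f_T=e_T-e$. The function $f_T\ge0$ is positive where $e$ is, and its support is compact and disjoint from $\Gamma_+$.

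By Lemma \ref{lem:flow}(d), $\supp e$ is the disjoint union of two compact sets $S_\RR$ and $S_\infty$. In the past they tend uniformly to $\RR$ and to infinity respectively. Given $R'$, for $T$ large we therefore have
\[
\Phi_{-T}S_\RR\subset\{\rho<\epsilon/2\},\qquad\Phi_{-T}S_\infty\subset\{r>R',\ \dot r<0\}.
\]
On $S_\infty$ we have $\omega>0$, so $\ell^3e\les\omega^{2k+3}$. Lemma \ref{lem:key} gives $\ell^3e_T=(\ell^3e)\circ\Phi_T$. Where $r$ is large and $\dot r<0$, we have $\ell\ge K\gtrsim r^2\omega$ and $-\eta_r=\bb\omega-\lb\ge2\omega-K/\Delta\gtrsim\omega$. Consequently
\[
e_T\les r^{-6}\omega^{2k}\les r^{-6-2k}|\eta|^{2k}\qquad\text{on }\Phi_{-T}S_\infty,
\]
uniformly in $T$. Choose $R'$ beyond the supports of $f_\Gamma$ and $e$, and so large that $e_T<\mathsf w_0|\eta|^{2k}$ for $r>R'$. Then fix $T$.

\emph{Step 3: the redshift.} Let $f_\RR=\chi_0(\rho)\lb^{2k}$, where $\chi_0$ is nonincreasing, equals $1$ on $[0,\epsilon/2]$ and vanishes on $[\epsilon,\infty]$. By \eqref{eq:Ham} and Lemma \ref{lem:flow}(a),
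\[
\TT f_\RR\le(2k-3)\frac\beta{\dot\tau}f_\RR\le0 .
\]
Since $k\ge2$, this is strictly negative on $\{\rho\le\epsilon/2\}$. Choose $C_2$ such that $C_2\TT f_\RR+e_T\le0$ there. By \eqref{eq:e}, $f=C_1f_\Gamma+f_T+C_2f_\RR$ satisfies (i)--(iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:cond}}

Adjoints refer to the inner product $\langle v,v\rangle=\int_\Sigma J^\tau[v]$. Pseudodifferential operators are classical and properly supported in $\{r>M\}$. The sign $\equiv$ means equality modulo smoothing operators.

\subsubsection{Reduction to scalar symbols}

The principal symbol of $-i\HH$ is Hermitian. It has two distinct double eigenvalues $\omega_\pm(\eta)=\pm\omega(\pm\eta)$, with eigenprojections $\pi_\pm$. The range of $\pi_+(\eta)=\pi_-(-\eta)$ is the space of polarizations. Because the eigenvalues are distinct, there are operators $\Pi_\pm$ of order $0$ with symbols $\pi_\pm$ such that
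\[
\Pi_++\Pi_-=1,\qquad\Pi_\pm^2\equiv\Pi_\pm,\qquad[\HH,\Pi_\pm]\equiv0 .
\]
This is the standard decoupling of \cite[Ch.~IX]{Ta}. The commutator of $\HH$ with a projection is off-diagonal, and it is removed order by order by conjugating the projection.

We describe the $+$ part. The $-$ part is obtained by composing all symbols with $\eta\mapsto-\eta$. Let $\HH_+=\HH\Pi_++\HH'\Pi_-$, where $\HH'$ has principal symbol $i\omega$. Then $\HH_+$ has scalar principal symbol $i\omega$, and $\HH_+\Pi_+\equiv\Pi_+\HH$. Moreover
\[
\Pi_+^*(\HH_++\HH_+^*)\Pi_+\equiv\Pi_+^*(\HH+\HH^*)\Pi_+ .
\]
By Lemma \ref{lem:div}, $\HH+\HH^*$ is the matrix of the form $\ZZ$. By Lemma \ref{lem:key}, the $\pi_+\pi_+$ block of the symbol of $\HH_++\HH_+^*$ is therefore $\mathsf z\pi_+$. The other blocks can be prescribed through the order zero part of $\HH'$. We may thus arrange that
\[
\HH_+=iW+\tfrac12Z,
\]
where $W,Z$ are formally self-adjoint with scalar principal symbols $\omega,\mathsf z$. If $F$ has order $2k$ and scalar principal symbol $f$, then
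\[
\mathcal C(F):=F\HH_++\HH_+^*F
\]
has order $2k$ and principal symbol $-\TT f$.

\subsubsection{The trapped set}

Fix formally self-adjoint operators $F_0,X,Y$ whose principal symbols near $\Gamma$ are $f_0$, $x\sqrt{f_0}$ and $(y/\omega)\sqrt{f_0}$. In this step $v$ is microlocalized in a small conic neighborhood of $\Gamma$, and inequalities hold up to $O(\|v\|^2_{H^{k-1}})$ and smoothing terms.

Since $\TT f_0=0$, we have $|\langle\mathcal C(F_0)v,v\rangle|\le C_0\|v\|^2_{H^{k-1/2}}$. Next,
\[
-\mathcal C(XY)=X\big(i[W,Y]-\tfrac12YZ\big)+\big(i[W,X]-\tfrac12ZX\big)Y .
\]
By $\TT f_0=0$ and Lemma \ref{lem:flow}(c), the two brackets equal $G_1X$ and $YG_2$ modulo order $k-1$. Here $G_1,G_2$ have order $0$ and positive principal symbols. G\aa rding's inequality gives
\[
-\Re\langle\mathcal C(XY)v,v\rangle\gtrsim\|Xv\|^2+\|Yv\|^2 .
\]
On $\Gamma$ we have $\dot x=\dot y=0$, so the Poisson bracket of $x$ and $y$ can be computed at fixed $\omega$. It equals $\pm\partial y/\partial\eta_r=\pm2\sqrt\Delta\ne0$. Hence $[X,Y]$ is elliptic of order $2k-1$ near $\Gamma$, and
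\[
\|Xv\|^2+\|Yv\|^2\ge|\langle[X,Y]v,v\rangle|\gtrsim\|v\|^2_{H^{k-1/2}} .
\]
None of these constants depends on $N$. For $N$ large, $F_N=F_0-\frac N2(XY+YX)$ therefore satisfies
\begin{equation}\label{eq:trap}
\langle\mathcal C(F_N)v,v\rangle\gtrsim\|Xv\|^2+\|Yv\|^2+\|v\|^2_{H^{k-1/2}} .
\end{equation}

\subsubsection{Conclusion}

Apply Lemma \ref{lem:mult} with this $N$. Let $F_+$ be formally self-adjoint, with compactly supported kernel and principal symbol $f$, and microlocally equal to $C_1F_N$ near $\Gamma$. Define $F_-$ likewise. For $\KK$ and $C_3$ large, set
\[
\EE[v]=\EE_{\rm end}[v]+\sum_\pm\langle F_\pm\Pi_\pm v,\Pi_\pm v\rangle+C_3\|v\|^2_{L^2(\KK)} .
\]
By Lemmas \ref{lem:ends} and \ref{lem:mult}(i), the principal symbol of $\EE$ is positive definite. Near $r=M$ and for large $r$, the operators $F_\pm$ do not contribute. So G\aa rding's inequality gives $\EE\simeq E^k_p$. By \eqref{eq:ends},
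\[
2\Re\EE(\HH v,v)\ge\sum_{|\gamma|\le k}\int_\Sigma\mathsf w|\dk^\gamma v|_\bullet^2+\sum_\pm\langle\mathcal C(F_\pm)\Pi_\pm v,\Pi_\pm v\rangle-C\|v\|_{H^1(\KK)}\|v\|_{L^2(\KK)} .
\]
The principal symbol on the right is at least
\[
\sum_\pm\big(\mathsf w_0|\eta|^{2k}-(\TT f)(\pm\eta)\big)\pi_\pm .
\]
By Lemma \ref{lem:mult}(ii), it is positive definite off $\Gamma\cup(-\Gamma)$.

Take a microlocal partition of unity which is constant near $\Gamma\cup(-\Gamma)$. Near that set $\mathsf w=0$, and we apply \eqref{eq:trap} to each of $\Pi_\pm v$ that is trapped there. Elsewhere we apply G\aa rding's inequality, or the positivity of $\mathsf w$ at the two ends. This controls $\Mor^k_p[v]$, and $k$ derivatives microlocally off $\Gamma\cup(-\Gamma)$. The commutators with the partition have order $2k-1$ and are microsupported off that set. They are therefore absorbed, up to $C\|v\|^2_{H^{k-1}(\KK)}$. Finally,
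\[
\|v\|^2_{H^{k-1}(\KK)}\le\varepsilon\,\Mor^k_p[v]+C_\varepsilon\|v\|^2_{L^2(\KK)}
\]
for every $\varepsilon>0$. This proves \eqref{eq:cond}. \qed

\section{Mode solutions}\label{sec:modes}

In this section we prove Proposition \ref{prop:modes}.

\subsection{Preliminaries}

Let $v$ be an admissible mode with $\Im\omega\ge0$. After projecting, we may assume $\partial_\varphi v=imv$ with $m\in\mathbb Z$. Replacing $\partial_\tau$ by $-i\omega$ and $2a\partial_\varphi$ by $2iam$ makes \eqref{eq:sys} elliptic in $r>r_+$. So $v$ is smooth there. It is also in $H^k\subset H^2$ for $r<R_1$.

\begin{lemma}\label{lem:int}
The mode $v$ does not vanish identically in $r>r_+$.
\end{lemma}

\begin{proof}
Suppose it does. Let $n(t)$ be the integral of $-J^r=|U|^2+|\Delta||V|^2$ over the sphere $r=r_+-t$. Since $v\in H^2$ vanishes for $r>r_+$, we have $n(t)=o(t^3)$ as $t\to0$. Apply Lemma \ref{lem:div} to $e^{-i\omega\tau}v$. Using $\Im\omega\ge0$ and $\Delta'/|\Delta|\le1/t$, we get
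\[
n'\le-\int_{\mathbb S^2}\ZZ[v]\le\big(3t^{-1}+Ct^{-1/2}\big)n .
\]
Gr\"onwall's inequality for $t^{-3}n$ gives $n=0$. So $v=0$, a contradiction.
\end{proof}

\subsection{Real frequencies}

We use the results of \cite{H} in the following form. Our $K$ has the opposite sign to the one there.

\begin{theorem}[Hintz \cite{H}]\label{thm:Hintz}
Let $a^2+Q^2<M^2$, $Q\ne0$, $\omega\in\mathbb R$ and $m\in\mathbb Z$. Set
\[
\xi_0=\frac{2\omega Q^2}{M^2-Q^2},\qquad c_0=\frac{3M}{2Q},\qquad\mathsf R=-\frac{\xi_0}Q(Mr-Q^2)+ic_0 .
\]
Let $e^{-i\omega t_++im\varphi}(U,V)(r,\theta)$ be a smooth solution of \eqref{eq:sys} in $r>r_+$.
\begin{enumerate}
\item[(i)] (Separation: Steps 1--3 of \cite{H}.) The solution is determined by a sequence of pairs $(w,w_\sharp)(r)$, each attached to an eigenvalue $\lambda\in\mathbb R$ of a self-adjoint angular operator. The functions $w$ and $rw_\sharp$ are angular integrals of $(U,rV)$ against bounded kernels that are smooth in $r\in[r_+,\infty)$. They satisfy
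\begin{equation}\label{eq:ODE}
w'=(\mathsf R+i\lambda)w_\sharp,\qquad\Delta w_\sharp'=(\mathsf R-i\lambda)w+(\Delta'+2iK+2i\xi_0\Delta)w_\sharp .
\end{equation}
\item[(ii)] (Mode stability: Steps 4--5 of \cite{H}.) Such a pair vanishes if it is smooth at $r_+$ and outgoing. For $\omega\ne0$, outgoing means $e^{-i(\xi_0+2\omega)r}(w,w_\sharp)=O(r^C)$ for some $C$. For $\omega=0$ it means $(w,rw_\sharp)=O(r)$. In both cases all $r\partial_r$ derivatives must obey the same bound.
\end{enumerate}
\end{theorem}

For $\omega=0$, the angular operator of \cite{H} is a sum of two anticommuting self-adjoint terms. One of them is a constant matrix with square $c_0^2$. Hence $\lambda^2\ge c_0^2$ in that case.

\begin{proof}[Proof of Proposition \ref{prop:modes}(a)]
Let $\mathbf w=(w,rw_\sharp)$ come from an admissible mode with real $\omega$. Then $\mathbf w\in H^2$ near $r_+$, and
\begin{equation}\label{eq:int}
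\int^\infty r^{p-7}|\mathbf w|^2\,dr<\infty .
\end{equation}
By Theorem \ref{thm:Hintz} and Lemma \ref{lem:int}, it suffices to show that $\mathbf w$ is smooth at $r_+$ and outgoing.

The point $r_+$ is a regular singular point of \eqref{eq:ODE}, with exponents $0$ and $1+i\kappa_+$, where $\kappa_+=2K(r_+)/\Delta'(r_+)$ is real. A solution that is not smooth has leading singular term $(r-r_+)^{1+i\kappa_+}$ if $\kappa_+\neq0$, and $(r-r_+)\log(r-r_+)$ if $\kappa_+=0$. Neither is in $H^2$.

At infinity, $\mathbf w'=(\mathbf A_0+r^{-1}\mathbf A_1+\dots)\mathbf w$. With $\varrho=-M\xi_0/Q$,
\[
\mathbf A_0=\begin{pmatrix}0&\varrho\\\varrho&2i(\omega+\xi_0)\end{pmatrix},\qquad
\mathbf A_1=\begin{pmatrix}0&Q\xi_0+i(c_0+\lambda)\\Q\xi_0+2M\varrho+i(c_0-\lambda)&3+4iM\omega\end{pmatrix}.
\]
Note that $\varrho^2=\xi_0(\xi_0+2\omega)$ and $-2\varrho c_0=3(\xi_0+2\omega)$.

If $\omega\ne0$, then $\mathbf A_0$ has the distinct eigenvalues $i\kappa$, $\kappa\in\{\xi_0,\xi_0+2\omega\}$, with left and right eigenvectors $(\varrho,i\kappa)$. So there is a basis of solutions of the form $e^{i\kappa r}r^{\gamma}$ times a classical symbol with nonzero limit. The exponent $\gamma$ is the corresponding diagonal entry of $\mathbf A_1$ in this eigenbasis, which gives
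\[
\Re\gamma=\frac{3\kappa(\xi_0+2\omega-\kappa)}{\varrho^2-\kappa^2}.
\]
This equals $3$ for $\kappa=\xi_0$ and $0$ for $\kappa=\xi_0+2\omega$. Since $p>0$, \eqref{eq:int} leaves only the second solution, which is outgoing.

If $\omega=0$, infinity is a regular singular point whose exponents satisfy $\gamma(\gamma-3)=\lambda^2-c_0^2\ge0$. The root $\gamma\ge3$ is excluded by \eqref{eq:int}. The other root is at most $0$, so $\mathbf w$ is outgoing.
\end{proof}

\subsection{Growing modes}

\begin{proof}[Proof of Proposition \ref{prop:modes}(b)]
Let $v$ be an admissible mode with $\Im\omega>0$.

Suppose first that \eqref{eq:main} holds. Cut off $v$ smoothly between $r=n$ and $r=2n$. The resulting data are compactly supported and in $H^k$, hence in $\mathcal X$. Their energy grows at most polynomially in $n$. The solution they launch equals $e^{-i\omega\tau}v$ in $\{r\le n-c_*\tau\}$. At $\tau=n/(2c_*)$ its energy is thus exponentially large in $n$. This contradicts \eqref{eq:main}.

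Now let $a=0$. We recall the classical argument \cite[Ch.~5]{Ch}. Set
\[
\hat U=r^{-3}(U_1,U_2),\qquad\hat V=r^3\Delta^{-1}(V_2,-V_1),\qquad\varpi=\Delta/r^4,\qquad\partial_\pm=\partial_{r_*}\pm\partial_t,
\]
where $dr_*=r^2dr/\Delta$. Then \eqref{eq:sys} becomes
\[
Q\,\partial_-\hat U=\varpi^2\Big(\mathsf S-\frac{4Q^2}r\Big)\hat V,\qquad
Q\,\partial_+\hat V=\varpi^{-1}\Big(\mathsf S-3M+\frac{2Q^2}r\Big)\hat U,\qquad
\mathsf S=\begin{pmatrix}3M&Q\eth\\-Q\eth'&0\end{pmatrix}.
\]
The operator $\mathsf S$ is elliptic and self-adjoint on the sphere. On harmonics of degree $l=1$ its eigenvalue is $\varkappa=0$. For $l\ge2$ its eigenvalues solve $\varkappa(\varkappa-3M)=Q^2n_l$, where $n_l=(l-1)(l+2)$. Project onto an eigenfunction and let $\Psi=\varpi^{-1}\partial_-(\varpi\hat V)$. Using $\partial_\pm r^{-1}=-\varpi$ and $\partial_{r_*}^2\log\varpi=\varpi(2-12M/r+12Q^2/r^2)$, we find
\[
\partial_+\Psi=-2Q\hat U+\varpi\mathsf V\hat V,\qquad\partial_-\partial_+\Psi=\varpi\mathsf V\Psi,\qquad\mathsf V=n_l+2-\frac{2\varkappa}r+\frac{4Q^2}{r^2}.
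\]
For $l=1$, $\mathsf V>0$. For $l\ge2$ we have $n_l\ge4$ and $\varkappa\le3M+Q^2n_l/(3M)$. Hence, for $r>M$,
\[
r^2\mathsf V\ge6r(r-M)+\frac{4Q^2}{3M}(3M-2r)>0 .
\]
On $\Sigma$, the function $\Psi=-r^2\Lb(\varpi\hat V)$ is bounded near $r_+$ and lies in a polynomially weighted $L^2$ space at infinity. Since $\tau-t=-|r_*|+O(1)$, it belongs to $L^2(dr_*)$ at fixed $t$. There it solves $(-\partial_{r_*}^2+\varpi\mathsf V)\Psi=\omega^2\Psi$ with $\omega^2\notin[0,\infty)$. So $\Psi=0$.

Then $\varpi\hat V$ is a multiple of $e^{-i\omega t_+}$, which grows exponentially along $\Sigma$. Thus $\hat V=0$, and the formula for $\partial_+\Psi$ gives $\hat U=0$. This holds for every eigenfunction, contradicting Lemma \ref{lem:int}.
\end{proof}

\section{Estimates for the lower order term}\label{sec:lot}

\begin{proof}[Proof of Proposition \ref{prop:lot}(a)]
There are $v_n,h_n$ with $(\HH-i\omega_n)v_n=\iota^*h_n$ for the parameter $a_n$, with $\|\iota v_n\|=1$ and $h_n\to0$. Then
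\[
\Re\EE(\HH v_n,v_n)=-\Im\omega_n\,\EE[v_n]+\Re\langle h_n,\iota v_n\rangle\le\|h_n\| .
\]
By \eqref{eq:cond}, $\Mor^k_p[v_n]$ is bounded. In particular $v_n$ is bounded in $H^1(\KK)$. So $|\omega_n|\le\|\iota\HH v_n\|+\|\iota\iota^*h_n\|$ is bounded too. By Rellich's theorem, along a subsequence $(a_n,\omega_n)\to(a,\omega)$ and $v_n\to v$ in $L^2_{\rm loc}$. The limit satisfies $\|\iota v\|=1$, $\HH v=i\omega v$ and $\Mor^k_p[v]<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lot}(b)]
Let $u$ be the solution with data $u_0\in\DD$. Let $u^\flat$ solve the damped equation $\partial_\tau u^\flat+(\HH+\iota^*\iota)u^\flat=0$ in $\mathcal X$ with the same data. By \eqref{eq:cond}, $\frac d{d\tau}\EE[u^\flat]\le-c\,\Mor^k_p[u^\flat]$. Therefore
\[
\int_0^\infty\|\iota u^\flat\|^2\,d\tau\les\EE[u_0].
\]
The difference $u^\sharp=u-u^\flat$ has zero data and solves $(\partial_\tau+\HH)u^\sharp=\iota^*\iota u^\flat$.

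Let $\sigma_+=\max(\sigma(a),0)$. For $\Im\omega=\sigma\in(\sigma_+,\sigma_0)$, the transform $\widehat{u^\sharp}(\omega)=\int_0^\infty e^{i\omega\tau}u^\sharp\,d\tau$ lies in the domain of $\HH$. It satisfies $(\HH-i\omega)\widehat{u^\sharp}=\iota^*\widehat{\iota u^\flat}$. By \eqref{eq:res} and Plancherel's theorem,
\begin{equation}\label{eq:low}
\int_0^\infty e^{-2\sigma\tau}\|\iota u\|^2\,d\tau\les(1+C_*^2)\,\EE[u_0].
\end{equation}
By monotone convergence this also holds for $\sigma=\sigma_+$.

Suppose $\sigma_+>0$. Multiply $\frac d{d\tau}\EE[u]\le2\|\iota u\|^2$ by $e^{-2\sigma_+\tau}$ and integrate. With \eqref{eq:low}, this gives
\[
\int_0^\infty e^{-2\sigma_+\tau}\EE[u]\,d\tau\le C\,\EE[u_0],
\]
and by density the same holds for all $u_0\in\mathcal X$. Datko's theorem \cite[Thm.~V.1.8]{EN} states that a strongly continuous semigroup with square integrable orbits has negative growth bound. So $\sigma(a)<\sigma_+$, a contradiction.

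Hence $\sigma_+=0$. Integrating \eqref{eq:cond} in time and using \eqref{eq:low} with $\sigma=0$ gives \eqref{eq:main}.
\end{proof}

\appendix
\section{The scalar form of the system}\label{app}

In the notation of \cite[Section 2.3]{G}, with $P_F={}^{(\mathbf F)}\!P$, the transport equations are
\begin{align*}
P_F\big(\nabc_3A+\tfrac12\tr\underline X\,A\big)&=\tfrac12\DDc\hot\Bfr+3H\hot\Bfr-(3\overline P+2|P_F|^2)\Ffr,\\
\nabc_4\Bfr+3\overline{\tr X}\,\Bfr&=P_F\big(\overline{\DDc}\cdot A+\overline{\underline H}\cdot A\big)-(3\overline P-2|P_F|^2)\Xfr,\\
\nabc_3\Xfr+\tfrac12\overline{\tr\underline X}\,\Xfr&=-\overline{\DDc}\cdot\Ffr-\overline H\cdot\Ffr-2\Bfr,\\
\nabc_4\Ffr+\big(\tfrac32\overline{\tr X}+\tfrac12\tr X\big)\Ffr&=-\tfrac12\DDc\hot\Xfr-\tfrac12(3H+\underline H)\hot\Xfr-P_FA .
\end{align*}
In the outgoing frame $e_4=\Delta^{-1}L$, $e_3=\Delta|q|^{-2}\Lb$, the background values are
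\begin{gather*}
\tr X=\frac2q,\qquad\tr\underline X=-\frac{2\Delta}{|q|^2\bar q},\qquad H^\circ=\frac\alpha{|q|^2},\qquad\underline H^\circ=-\frac\alpha{q^2},\\
P_F=\frac Q{\bar q^2},\qquad3\overline P\pm2|P_F|^2=-\frac{2\mu_\mp}{\bar q^3}.
\end{gather*}
Up to a constant factor, $\Psi^\circ$ is the component of $\Psi$ in the Kinnersley tetrad. If $\Psi$ has rank $s$ and signature $\varsigma$, then
\begin{align*}
(\nabc_4\Psi)^\circ&=\Delta^{-1}L\Psi^\circ,\\
(\nabc_3\Psi)^\circ&=\frac\Delta{|q|^2}\Big(\Lb-\varsigma\frac{\Delta'}\Delta-\frac{s-\varsigma}q+\frac{s+\varsigma}{\bar q}\Big)\Psi^\circ,\\
(\DDc\hot\Psi)^\circ&=\frac1q\Big(\eth+(\varsigma-1)\frac\alpha q\Big)\Psi^\circ\qquad(s=1),\\
(\overline{\DDc}\cdot\Psi)^\circ&=\frac2{\bar q}\Big(\eth'-(\varsigma+2)\frac\alpha{\bar q}\Big)\Psi^\circ\qquad(s=2).
\end{align*}
For $E=H$ or $\underline H$, we have $(E\hot\Psi)^\circ=E^\circ\Psi^\circ$ and $(\overline E\cdot\Psi)^\circ=2\overline{E^\circ}\Psi^\circ$. The values of $(s,\varsigma)$ for $A,\Bfr,\Xfr,\Ffr$ are $(2,2),(1,1),(1,2),(2,1)$. Multiply the four equations by
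\[
\frac{q\bar q^3\Delta}Q,\qquad\frac{\bar q^3\Delta^2}{2Q},\qquad|q|^2\Delta,\qquad-2q\Delta^2
\]
respectively, and use $\partial_\theta\bar q=-\partial_\theta q=\alpha$. With \eqref{eq:UV}, this gives \eqref{eq:sys}.

\end{document}
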